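\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\F}{\mathbb F}
\newcommand{\R}{\mathbb R}\newcommand{\EE}{\mathbb E}\newcommand{\cT}{\mathcal T}
\newcommand{\cO}{\mathcal O}\newcommand{\cP}{\mathcal P}\newcommand{\cS}{\mathcal S}
\newcommand{\fa}{\mathfrak a}\newcommand{\fp}{\mathfrak p}\newcommand{\fg}{\mathfrak g}
\newcommand{\eps}{\varepsilon}\newcommand{\Kcyc}{K^{\mathrm{cyc}}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\vol}{vol}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}\newtheorem*{rem}{Remark}
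\numberwithin{equation}{section}

\title{Elliptic Curves with Full 2-Torsion: Uniform Criteria for Maximal Adelic Image}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Corwin, Feng, Li and Trebat-Leder characterized the elliptic curves with full 2-torsion whose adelic Galois representation is maximal. Their criterion imposes a condition at every prime $\ell$. We show that, over any number field, the conditions beyond a bound independent of the curve hold automatically, and that apart from finitely many $j$-invariants only $\ell=2,3,5$ matter. To do so, we answer Serre's uniformity question over every number field for curves with at least four rational torsion points, and for semistable curves. We also construct congruence families with maximal image over every number field other than $\Q$.
\end{abstract}

\maketitle

\section{Introduction and Statement of Results}

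Let $E$ be an elliptic curve over a number field $K$. The action of $G_K=\Gal(\overline K/K)$ on the torsion of $E$ gives the mod $m$ and adelic representations
\[
\rho_{E,m}\colon G_K\to\GL_2(\Z/m\Z),\qquad \rho_E\colon G_K\to\GL_2(\widehat\Z).
\]
Serre \cite{Se} proved that $\rho_E$ has open image if $E$ has no complex multiplication (CM). He asked whether $\rho_{E,\ell}$ is then surjective for all primes $\ell$ above a bound depending only on $K$. Greicius \cite{Gr} found the first example with $\rho_E$ surjective, and Zywina \cite{Zy1} showed that the image is as large as possible for almost all curves.

Corwin, Feng, Li and Trebat-Leder \cite{CFLT} studied the curves with full 2-torsion,
\[
E_{a,b}\colon y^2=x(x-a)(x-b),\qquad a,b\in K.
\]
Here $\rho_E$ takes values in the group $V$ of matrices congruent to the identity modulo $2$. We say that $E$ has \emph{maximal image} if $\rho_E(G_K)\supseteq V\cap\SL_2(\widehat\Z)$. When $K\cap\Q^{\mathrm{cyc}}=\Q$, this means that $\rho_E(G_K)=V$. Theorem 1.1 of \cite{CFLT} characterizes this equality by conditions which include $\ell$-adic surjectivity for every odd $\ell$. The tests given there reduce these to a finite list when $K$ is cubic and $j(E)$ is not integral, and the list depends on $E$. We obtain a finite list that is the same for all curves, over any field.

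\begin{thm}\label{criterion}
For every number field $K$ there is a constant $C(K)\ge5$ such that $E=E_{a,b}$ has maximal image if and only if the following three conditions hold:
\begin{enumerate}
\item none of the seven nonempty products of $a$, $b$, $a-b$ is a square in $\Kcyc$;
\item $\rho_{E,9}(G_{\Kcyc})=\SL_2(\Z/9\Z)$;
\item $\rho_{E,\ell}(G_K)\supseteq\SL_2(\F_\ell)$ for the primes $5\le\ell\le C(K)$.
\end{enumerate}
If $j(E)$ lies outside a finite set depending only on $K$, then $9$ may be replaced by $3$ in \textup{(2)}, and $C(K)$ by $5$ in \textup{(3)}.
\end{thm}

\begin{rem}
Suppose that $K\cap\Q^{\mathrm{cyc}}=\Q$, as in \cite{CFLT}. Then, apart from finitely many $j$-invariants, $\rho_E(G_K)=V$ exactly when $\rho_{E,3}$ and $\rho_{E,5}$ are surjective and none of the seven products lies in $\Q^\times K^{\times2}$.
\end{rem}

The substance of Theorem \ref{criterion} is the existence of $C(K)$, which comes from the following result.

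\begin{thm}\label{uniform}
Let $K$ be a number field and $S$ a finite set of primes of $K$. There is a constant $C(K,S)$ with the following property. If $E/K$ has no CM, and at each prime outside $S$ some quadratic twist of $E$ is semistable, then $\rho_{E,\ell}$ is surjective for all $\ell>C(K,S)$.

In particular, a bound depending only on $K$ holds for all non-CM curves with $\#E(K)_{\mathrm{tors}}\ge4$, and for all semistable non-CM curves.
\end{thm}

Over $\Q$, Lemos \cite{Le} answered Serre's question for curves with a rational isogeny, using the formal immersion method of Mazur and of Darmon and Merel \cite{DM}. Over totally real fields, Anni and Siksek \cite{AS} proved that for curves semistable outside $S$, a large nonsurjective prime must come from a congruence with one of finitely many CM curves. The work of Momose and of Larson and Vaintrob \cite{LV} on isogeny characters stops at the same obstacle. Most of this paper is spent removing it.

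In \cite{CFLT}, an infinite family with maximal image is constructed by congruences over the cubic field of discriminant $-31$. Such families exist over every field for which condition (1) can hold.

\begin{thm}\label{family}
Let $K\ne\Q$. There are $a_0,b_0\in\cO_K$ and a nonzero ideal $\mathfrak m$ such that $E_{a,b}$ has maximal image for all $a,b\in\cO_K$ with $(a,b)\equiv(a_0,b_0)\pmod{\mathfrak m}$.
\end{thm}

We outline the proof of Theorem \ref{uniform}. A congruence with a CM curve gives two points on a modular curve, a non-CM point $P$ and a Heegner point $H$, on which Galois acts through the same torus of order about $\ell$. By theorems of Gross--Zagier and Kolyvagin type, the trace of $P$ is proportional to that of $H$ in many factors of the Jacobian. An inequality in the style of Vojta \cite{Vo} forbids this. Ordinarily $H$ would have too small a height for such an inequality. But the torus turns $(H,P)$ into about $\ell$ pairs of points, and their contributions add.

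Besides Vojta's divisor, we use Mumford's gap inequality \cite{Mu}, Bost's slope method \cite{Bo} and Zhang's comparison of slopes with small points \cite{Zh2}. Playing one known point against all others is the idea of Bombieri's Thue--Siegel principle \cite{Bm}. Parent \cite{Pa} earlier combined Arakelov theory with Mordell--Weil information to bound heights on modular curves.

We do not settle Serre's question for all curves, and we do not compute the constants. The finite set in Theorem \ref{criterion} comes from Faltings' theorem.

\section{The Criteria}

\subsection{Proof of Theorem \ref{criterion}}
We assume Theorem \ref{uniform} and take $C(K)$ from it. The three conditions are clearly necessary, since $K(E[4])=K(i,\sqrt a,\sqrt b,\sqrt{a-b})$. Conversely, assume them, and note that (3) at $\ell=5$ excludes CM. Put
\[
\Gamma=\rho_E(G_{\Kcyc})=\rho_E(G_K)\cap\SL_2(\widehat\Z)\subseteq U_1\times\prod_{\ell\ge3}\SL_2(\Z_\ell),
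\]
where $U_1$ is the closure of $\Gamma(2)$ in $\SL_2(\Z_2)$.

The pro-$2$ group $U_1$ has three generators, so its Frattini quotient is its image $(\Z/2\Z)^3$ modulo $4$. Thus $\Gamma$ surjects onto $U_1$ by (1). It surjects onto $\SL_2(\Z_3)$ by (2) and the refinement lemma of \cite[\S2.1]{CFLT}. For $\ell\ge5$, the reduction of $\Gamma$ contains the commutator subgroup of $\rho_{E,\ell}(G_K)$. This is $\SL_2(\F_\ell)$ by (3) and Theorem \ref{uniform}, and so $\Gamma$ surjects onto $\SL_2(\Z_\ell)$. The simple quotients of the factors are $\Z/2\Z$, $\Z/3\Z$ and the groups $\mathrm{PSL}_2(\F_\ell)$. They are distinct, so Goursat's lemma shows that $\Gamma$ is the whole product.

For the last assertion, suppose that $\Gamma$ is not surjective modulo $n$, where $n$ is a prime with $7\le n\le C(K)$, or $n=9$ and $\Gamma$ is surjective modulo $3$. Then $E$ gives a $K$-point on one of finitely many modular curves of level $2n$. If $n$ is prime and divides the order of $\Gamma \bmod n$, this curve covers $X_0(4n)$, which has genus $(n-3)/2$. Otherwise it has no elliptic points, degree $6d$ over the $j$-line for some $d$, and all cusps of width $2n$. (For $n=9$, use that $\mathfrak{sl}_2(\F_3)$ is irreducible.) Its genus is then $1+d(n-3)/2n$. In both cases the genus is at least $2$, and Faltings' theorem applies. \qed

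\subsection{Proof of Theorem \ref{uniform}}
If $E[\ell]\otimes\overline\F_\ell$ has one-dimensional composition factors $\psi_1,\psi_2$, we call $\psi_1/\psi_2$ the \emph{ratio character} of $E$. It is defined up to inversion. The following is proved in Sections \ref{heights}--\ref{heegner}.

\begin{prop}\label{cm}
Let $K/\Q$ be a finite Galois extension containing an imaginary quadratic field $F$, and let $E'/K$ have CM by $\cO_F$. For all large $\ell$, no non-CM curve $E/K$ has the same ratio character as $E'$.
\end{prop}

Let $E$ be as in Theorem \ref{uniform}, with $\ell$ large and $\rho_{E,\ell}$ not surjective. At a prime outside $S$ and not above $\ell$, inertia acts projectively through an $\ell$-group. At a prime above $\ell$, inertia has ratio character
\begin{equation}\label{inertia}
\theta^{\pm(\ell+1)}\quad\text{or}\quad\theta^{\pm(\ell-1)},
\end{equation}
where $\theta$ is a fundamental character of order $\ell^2-1$ \cite[\S\S1.11--1.12]{Se}. Hence the projective image has an element of order at least $\ell-1$. So the image lies in a Borel subgroup or in the normalizer of a Cartan subgroup. In the second case, the same description of inertia shows that the Cartan subgroup cuts out an extension of degree at most $2$ unramified outside $S$. Thus $E$ has a ratio character $r$ over a field $L$ from a fixed finite list.

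By \cite[Theorem 1]{LV}, for $\ell$ large in terms of $L$, either $r^6=1$, or $r^6=r'^6$ for the ratio character $r'$ of a CM curve $E'/L$ whose CM field lies in $L$. The first case contradicts \eqref{inertia}. Twists and isogenies do not change $r'^6$, so we may take $E'$ from a fixed finite list of curves with CM by maximal orders. Add their bad primes to $S$. Now $r/r'$ has order dividing $6$. It is unramified above $\ell$ by \eqref{inertia}, hence unramified outside $S$. All such characters become trivial over one Galois number field, and over that field we contradict Proposition \ref{cm}.

Finally, suppose that $\#E(K)_{\mathrm{tors}}\ge4$. By Merel's theorem \cite{Me}, we can fix $S$ containing all primes that divide $6\,\#E(K)_{\mathrm{tors}}$. At a prime outside $S$ of potentially good reduction, inertia acts through an automorphism of the reduced curve with at least four fixed points. This automorphism is $\pm1$, so a quadratic twist has good reduction. At a potentially multiplicative prime, a quadratic twist is a Tate curve. \qed

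\section{Constructing an Infinite Family}

\begin{proof}[Proof of Theorem \ref{family}]
Let $n=9\prod_{5\le\ell\le C(K)}\ell$ and $K_n=K(\mu_n)$. The geometric monodromy group $\Gamma(2)$ of the Legendre family surjects onto $\SL_2(\Z/n\Z)$. By Hilbert irreducibility, some $E_{a_1,b_1}$ with $a_1,b_1\in\cO_K$ has mod $n$ image $\SL_2(\Z/n\Z)$ over $K_n$. Choose finitely many good primes whose Frobenius elements meet every conjugacy class, and require $(a,b)\equiv(a_1,b_1)$ modulo the primes of $K$ below them. By Jordan's lemma, $E_{a,b}$ also has image $\SL_2(\Z/n\Z)$ over $K_n$. This gives (3).

Next choose three large primes $p_1,p_2,p_3$ that split completely in $K$, and primes $\fp_i\ne\fp_i'$ above $p_i$. Require that the $i$th of $a,b,a-b$ have valuation $1$ at $\fp_i$, and that all other valuations of these three numbers at the six primes be zero. All primes above $p_i$ have the same inertia group in $\Kcyc$. Each of the seven products has odd valuation at some $\fp_i$ and is a unit at $\fp_i'$, so (1) holds.

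The abelianization of $\SL_2(\Z/9\Z)$ has order $3$ and is generated by a transvection. The resulting cubic character of $G_{K_n}$ is ramified above $\fp_1$, where $v(j)=-2$, and unramified above $\fp_1'$. So it is nontrivial on $G_{\Kcyc}$, and (2) holds. The Chinese remainder theorem combines these conditions.
\end{proof}

\section{Heights on Modular Curves}\label{heights}

Until the end of Section \ref{heegner}, we fix $K,F,E'$ as in Proposition \ref{cm} and suppose that $E$ contradicts it for a large $\ell$. Implied constants depend only on $K$ and $E'$, and $o(1)$ refers to $\ell\to\infty$. We write $A\lesssim B$ if $A\ll_\eps\ell^\eps B$ for every $\eps>0$.

\subsection{The curves}
The projective representation on $E'[\ell]$ is a character
\[
\tau\colon G_K\to\cT=(\cO_F/\ell)^\times/\F_\ell^\times\subset\PGL_2(\F_\ell).
\]
It is already surjective on inertia at $\ell$. Put $k=\#\cT=\ell\pm1$. The common ratio character has order $k$. Hence $\rho_{E,\ell}$ lies in a Borel subgroup if $\ell$ splits in $F$, and in a nonsplit Cartan subgroup if $\ell$ is inert. In the split case, put $N=\ell$ and let $U$ be the unipotent radical of one of the two Borel subgroups containing $\cT$. In the inert case, put $N=\ell^2$ and $U=1$.

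Let $X/\Q$ be the modular curve classifying elliptic curves with a basis of the $\ell$-torsion modulo scalars and $U$. It has two geometric components, which are copies of $X_1(\ell)$ in the split case and of $X(\ell)$ in the inert case. Let $g$ be the sum of their genera, $I$ the degree of $j$ on each, and $J$ the Jacobian of $X$. Then $I\sim6g\asymp kN$. The group $\cT$ acts on $X$ over $\Q$. So does an involution $w$ that inverts $\cT$: the Fricke involution in the split case, and an element of the normalizer of $\cT$ in the inert case.

For a suitable choice of $U$ and of bases, $E'$ and $E$ give points $H,P\in X(\overline\Q)$ with
\begin{equation}\label{galois}
\sigma H=\tau(\sigma)H,\qquad\sigma P=\tau(\sigma)P\qquad(\sigma\in G_K).
\end{equation}
The field of definition of $H$ over $F$ is the ring class field $F[\ell]$ of conductor $\ell$, and the stabilizer of $H$ in $\cT$ is $\cO_F^\times/\pm1$. All conjugates of $H$ over $F$ satisfy \eqref{galois}. Put
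\[
h=h(j(E))+\sqrt\ell,\qquad\kappa=\sqrt{h/g}.
\]

\subsection{Hecke curves}
A \emph{Hecke curve} $Z\subset X\times X$ is the correspondence attached to a double coset in $\PGL_2(\mathbb A_f)$. It is irreducible over $\Q$, and both its projections have the same degree $\deg Z$. For $\ell\nmid m$, let $C_m$ be the curve of cyclic $m$-isogenies and $T_m=\sum_{a^2\mid m}C_{m/a^2}$. Let $\Delta=C_1$ be the diagonal.

Give $\EE=\End_\Q(J)\otimes\R$ the inner product $(u,u')=\tr(u^*u'\mid H^1(X))$ and the norm $\|\cdot\|$. By the Eichler--Shimura relation, $\EE$ commutes with every $T_m$. Let $C$ be a $\Q$-irreducible curve whose projections have degrees $p,q\geq1$. Intersection theory on $X\times X$ gives
\begin{equation}\label{castel}
\|C\|^2\le4pq+2g\min(p,q),\qquad(Z,Z')\le4\deg Z\deg Z'\quad(Z\ne Z').
\end{equation}
Indeed $\|C\|^2=4pq-C^2$, and adjunction with Riemann--Hurwitz gives $C^2\ge-2g\min(p,q)$. The second inequality follows from $Z\cdot Z'\ge0$.

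The next lemma is in the spirit of Clozel and Ullmo \cite{CU}.

\begin{lemma}\label{small}
If $C$ is not a Hecke curve, then $\min(p,q)\gg g$.
\end{lemma}

\begin{proof}
By symmetry, suppose that $p/g$ is small. The divisors $W(x)=C(T_2x)-T_2(Cx)$, for $x$ in one component, are linearly equivalent. The gonality of each component is $\gg g$ \cite{Ab}, so they are all equal. Taking $x$ transcendental shows that $W=0$. Thus $CT_2=T_2C$ as correspondences. The only finite sets stable under $T_2$ consist of cusps, so $C$ sends cusps to cusps.

In the usual coordinates on the upper half-plane, a branch of $C$ at a cusp has the form $f(z)=\alpha z+\beta+e(z)$. Here $\alpha\in\Q_{>0}$, and $e$ is a Puiseux series in $e^{2\pi iz}$ without constant term. Up to integer translations there are finitely many branches. Take $f$ with $\alpha$ maximal. Then $f(2z)$ is a branch of $T_2C$, and maximality forces $f(2z)\in2f_1(z)+\Z$ for a branch $f_1$ with the same $\alpha$. Passing from $f$ to $f_1$ doubles the order of $e$ and halves $\beta$ modulo $\Q$. By finiteness, some branch has $e=0$ and $\beta\in\Q$. It lies on a Hecke curve, which must be $C$.
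\end{proof}

\begin{lemma}\label{fixed}
Let $Z\ne\Delta$ have degree at most $g^2$. Then $\Delta\cdot Z\lesssim\ell\deg Z$, except that a term $O(\ell^2r)$, coming from the cusps, must be added if $\ell$ is inert and $Z=C_{r^2}$.
\end{lemma}

\begin{proof}
We may assume that $Z$ preserves the components. On a component $\Gamma\backslash\mathbb H$, it is given by $\Gamma\alpha\Gamma$ with $\alpha$ primitive integral of determinant $m$. Noncuspidal intersections are transversal on each branch and come from elliptic $\gamma\in\Gamma\alpha\Gamma$. There are $\lesssim m$ conjugacy classes of elliptic matrices of determinant $m$ under $\SL_2(\Z)$. Each contributes at most the number $n(\gamma)$ of cosets of $\Gamma$ that conjugate $\gamma$ into $\Gamma\alpha\Gamma$.

If $\gamma$ is not scalar modulo $\ell$, then $n(\gamma)\ll\ell\deg Z/m$. For $\Gamma(\ell)$ this holds because $\deg Z\ge m$ and the centralizer of $\gamma$ modulo $\ell$ has order $O(\ell)$. For $\Gamma_1(\ell)$ there are three cases.
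\begin{itemize}
\item If $\alpha$ is not upper triangular modulo $\ell$, then $\deg Z\ge\ell m$ and $n(\gamma)\ll\ell^2$.
\item If it is upper triangular and not nilpotent, then $\deg Z\ge m$ and $n(\gamma)\ll\ell$, because $\gamma$ has at most two eigenlines.
\item If it is upper triangular and nilpotent, then $\deg Z\ge m/\ell$ and $n(\gamma)\ll1$, because $\Gamma\alpha\Gamma\equiv\pm\alpha\pmod\ell$.
\end{itemize}
If $\gamma$ is scalar modulo $\ell$, then $\ell^2$ divides its discriminant, so $m\ge\ell^2/4$. There are $\lesssim(1+\sqrt m/\ell^2)\sqrt m/\ell$ such classes, and $n(\gamma)\ll\ell^3$. They contribute $\lesssim\ell m\le\ell\deg Z$.

Each cusp contributes at most $\deg Z$. Only $O(\ell)$ cusps are fixed, unless we are on $X(\ell)$ and $\alpha$ is scalar modulo $\ell$. In that case each cusp contributes at most $\sum\min(a,d)$, taken over $ad=m$ with $a\equiv d\pmod\ell$. A term with $a\ne d$ is at most $m/\ell$, and the term $a=d$ gives the exception.
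\end{proof}

\begin{lemma}\label{orth}
Let $R=\sum a_ZZ$ with $a_Z\ge0$ and $\deg Z\le g$, and put $B=\sum a_Z\deg Z$. Then
\[
g\sum a_Z^2\deg Z\lesssim\|R\|^2+\ell B^2 .
\]
\end{lemma}

\begin{proof}
The correspondence $Z^tZ'$ is a sum of Hecke curves of total degree $\deg Z\deg Z'$. It contains $\Delta$ only if $Z=Z'$, and then with multiplicity $\deg Z$. We have $\tr\Delta=2g$, and $\tr Z''\ge-\Delta\cdot Z''$ for the other Hecke curves. So the claim follows from Lemma \ref{fixed} once its exceptional term is bounded.

Let $\ell$ be inert, so that $g\asymp\ell^3$. Write $Z=Z_\ell C_m$ and $Z'=Z'_\ell C_{m'}$, with $Z_\ell,Z'_\ell$ double cosets at $\ell$. A curve $C_{r^2}$ occurs in $Z^tZ'$ only if $Z_\ell=Z'_\ell$ and $mm'$ is a square; call this relation $Z\sim Z'$. Since $T_mT_{m'}=\sum_{d\mid(m,m')}d\,T_{mm'/d^2}$, the sum of these $r$ with multiplicity is $\lesssim\sqrt{\deg Z\deg Z'}$. An equivalence class has at most $\ell^{3/4}$ members of degree at most $\ell^{3/2}$. Splitting at this degree gives
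\[
\ell^2\sum_{Z\sim Z'}a_Za_{Z'}\sqrt{\deg Z\deg Z'}\ll\ell^{11/4}\sum a_Z^2\deg Z+\ell^{1/2}B^2 .
\]
The first term is absorbed into the left side of the lemma.
\end{proof}

\subsection{Green functions}
Let $\xi=I^{-1}j^*\cO(1)$, with the metrics that define the Weil height. It is a nef adelic class of degree one on each component, with $\xi^2=0$ and height $h_\xi=h(j)/I$. Its curvature $\mu_v$ is pulled back from the unit circle or from the Gauss point.

We identify a point $x$ with the class of $x-\xi$ in $J(\overline\Q)\otimes\R$. Cusps give $0$, by the Manin--Drinfeld theorem. Let $\ip\cdot\cdot$ be the N\'eron--Tate pairing, normalized as minus the Arakelov pairing, and let $|x|^2=\ip xx$. Let $\fg_v(x,y)$ be the Green function of $\mu_v$ on a component, with $\int\fg_v(x,\cdot)\mu_v=0$. Sums over places carry the usual normalized weights. For $x\ne y$ in one component,
\begin{align}
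\sum_v\fg_v(x,y)&=h_\xi(x)+h_\xi(y)-\ip xy,\label{global}\\
\sum_{j(y')=j(y)}\fg_v(x,y')&=-\log|j(x)-j(y)|_v+\log^+|j(x)|_v+\log^+|j(y)|_v .\label{push}
\end{align}
For $u\in\EE$, let $L_u$ be the adelic class on $X$ with height $\ip{ux}x$, and let $c_v(u)$ be its curvature. It has degree $\frac12\tr u$ on each component and is nef if $u\ge0$.

\begin{lemma}\label{green}
\begin{enumerate}
\item For $v\nmid\ell\infty$, $\fg_v\ge0$ is the intersection multiplicity on the smooth model. For $v\mid\ell\infty$, $\fg_v\ge-O(g^{-1}\log\ell)$.
\item The integral $\int|\fg_v(x,\cdot)|\,c_v(1)$ vanishes for $v\nmid\ell\infty$, and is $O(\log\ell+\log(1+\log^+|j(x)|_v))$ otherwise.
\item If $u\ge0$, then $0\le\xi\cdot L_u\lesssim\tr(u)/g$.
\end{enumerate}
\end{lemma}

\begin{proof}
Over $\Z[1/\ell]$ the curve is smooth and $j$ is finite, which gives the claims for $v\nmid\ell\infty$. In general $\fg_v$ is superharmonic in each variable off the support of $\mu_v$. So in (1) we may take both points in that support.

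Let $v\mid\ell$. The reduction graph of $X(\ell)$ joins $\ell+1$ Igusa vertices to one vertex of genus $O(\ell^2)$ for each supersingular $j$, by edges of length $\asymp\ell^{-2}\log\ell$ \cite[\S2]{EP}. That of $X_1(\ell)$ joins two Igusa vertices by one edge of length $\asymp\ell^{-1}\log\ell$ for each supersingular $j$ \cite[V.2]{DR}. The measure $\mu_v$ lives on the Igusa vertices. Removing them leaves $\asymp\ell$ pieces, each adjacent to every Igusa vertex and of diameter $O(N^{-1}\log\ell)$. Each piece has $c_v(1)$-mass $O(N)$, by the formula for the canonical measure \cite{Zh1}.

The resistance between two Igusa vertices is therefore $O(g^{-1}\log\ell)$. By the maximum principle, $\fg_v$ on the graph is $O(g^{-1}\log\ell)$, except that it is $O(N^{-1}\log\ell)$ when both points lie in one piece. This gives (1) and (2).

Let $v\mid\infty$. The hyperbolic Green function is $2\pi\int_0^\infty(K_t-1/\mathrm{area})\,dt$, with $K_t\geq0$ the heat kernel. Over a compact part of the $j$-line, Selberg's eigenvalue bound gives $|K_t-1/\mathrm{area}|\ll e^{-3t/16}$ for $t\ge1$. Cutting the integral at $t\asymp\log I$ gives the lower bound $-O(I^{-1}\log I)$. There $\fg_v$ differs from this function by $I^{-1}$ times bounded functions of level one, and (1) follows. Every point lies in an embedded disc of fixed hyperbolic radius or in a standard cusp neighbourhood. So the Bergman measure $c_v(1)$ is at most a constant times the hyperbolic measure. Integrating \eqref{push} against the latter and using (1) gives (2).

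For (3), use the section of $\xi$ supported on the cusps. At finite places $|j|_v\le1$ on the reduction graph, so $\xi\cdot L_u=I^{-1}\int\log^+|j|\,c_\infty(u)$. As $u$ commutes with the $T_m$, the form $c_\infty(u)$ is a sum of terms $|f|^2$ with $f$ an eigenform. It suffices to prove $\int\log^+|j|\,|f|^2\lesssim1$ for an eigenform of norm one and level $U=1$.

For $Y\ge1$, the mass of $|f|^2$ above height $Y$ in the standard fundamental domain is $\sum_nA_ne^{-4\pi nY/\ell}$. Here $A_n$ is a fixed multiple of $n^{-1}\sum_{\gamma\in\PGL_2(\F_\ell)}|a_n(\gamma f)|^2$. For $Y\le1$ the same series is $O(1/Y)$, by unfolding. For $\ell\nmid n$ we have $A_n=\lambda(n)^2A_1$, with $\lambda(n)$ the normalized eigenvalue. Letting $Y\to0$ and using $L(1,f,\mathrm{ad})\gtrsim1$ \cite{HL} gives $A_1\lesssim1/\ell$. By Deligne's bound, the mass above $Y\ge1$ is then $\lesssim Y^{-1}e^{-Y/\ell}+e^{-Y}$, where the last term accounts for $\ell\mid n$. Now integrate over $Y$.
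\end{proof}

\subsection{Heights of points}
Call a point \emph{admissible} if it lies in $Z(x)$, where $\deg Z\le\ell^{10}$ and $x$ is a conjugate of $H$ or $P$. Admissible points have $h(j)\ll h$. By \eqref{global} and Lemma \ref{green}(1), there is a constant $c_0$ such that Mumford's inequality holds in the form
\begin{equation}\label{mumford}
\delta(x,y):=c_0\kappa^2-\ip xy\ \ge\sum_{v\nmid\ell\infty}\fg_v(x,y)\ge0
\end{equation}
for distinct admissible points. The sum is read as $0$ for points on different components.

\begin{lemma}\label{self}
Let $x$ be admissible, and let $x^\cT$ be the average of its $\cT$-orbit.
\begin{enumerate}
\item $|x|^2=(\frac16+o(1))h(j(x))+O_\eps(\ell^\eps)$ and $|x^\cT|^2\ll h/k$.
\item For fixed $m$ and $Z=\tau C_m\ne\Delta$ with $\tau\in\cT$, we have $\ip{Zx}x=o(h)$.
\item Let $\ell$ be inert, and let $e_\pi$ be the projector attached to one automorphic representation. Then $|e_\pi x|^2\lesssim\ell h/g$.
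\end{enumerate}
\end{lemma}

\begin{proof}
Comparing curvatures, and then intersecting with $\xi$, gives
\begin{equation}\label{quad}
\ip{ux}x=\deg(L_u)h_\xi(x)+\ip{b_u}x+\xi\cdot L_u-\sum_v\int\fg_v(x,\cdot)\,c_v(u),
\end{equation}
where $b_u$ is the class of $L_u-\deg(L_u)\xi$ in $J\otimes\R$. We have $|c_v(u)|\le\|u\|_{\mathrm{op}}c_v(1)$. So by Lemma \ref{green}, the last two terms are $O(\|u\|_{\mathrm{op}}(\ell^\eps+\log(2+h(j(x)))))$.

For $u=1$, the class $b_u$ vanishes, since the canonical class is cuspidal. This proves the first part of (1), for every noncuspidal point. The second part follows from \eqref{mumford}.

For $u=Z$, Lemma \ref{fixed} gives $\deg L_u=o(g)$. As in \cite{DL}, the class $-b_u$ is that of $\Delta\cap Z$, which consists of cusps and $\lesssim\ell$ CM points of bounded discriminant and multiplicity. By (1) and \eqref{global}, $|b_u|^2\lesssim\ell$. Since $b_u$ is $\cT$-invariant, $|\ip{b_u}x|\le|b_u||x^\cT|\lesssim\sqrt h$. This proves (2).

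For $u=e_\pi$ we have $\tr u\ll\ell$. Also $b_u=0$, because it is invariant under $\PGL_2(\F_\ell)$. Now (3) follows from \eqref{quad} and Lemma \ref{green}(1),(3).
\end{proof}

\section{Hecke Translates of the Non-CM Point}

\subsection{A positive relation}
Let $(x,y)$ be either $(H,P)$ or a pair of conjugates of $P$ over $F$, possibly equal. For $m\le\ell^4$ prime to $\ell$, put
\[
\delta(m,\tau)=\sum_{z\in\tau C_mx,\ z\ne y}\delta(z,y),\qquad\delta(m)=\sum_{\tau\in\cT}\delta(m,\tau).
\]
Since $P$ has no CM, at most one Hecke curve passes through $(x,y)$. If it has the form $\tau C_m$, put $m_0=m$; otherwise put $m_0=\infty$.

This curve is never of the form $w\tau C_m$. Indeed, $\sigma\in G_K$ acts on each conjugate of $P$ by $\tau(\sigma)$, up to $\cO_F^\times$. As $w$ inverts $\cT$, uniqueness of the curve would force $\tau(\sigma)^2\in\cO_F^\times/\pm1$ for all $\sigma$.

\begin{lemma}\label{null}
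For $\sqrt N\le M\le\ell^3$,
\[
\sum_{m\le M}\delta(m)\sqrt{M/m}\ll hM^2/N+h\sqrt{M/m_0}.
\]
\end{lemma}

\begin{proof}
The curve $X/\cT$ is $X_0(\ell)$ or $X_{\mathrm{ns}}(\ell)$. Its eigenforms correspond to the newforms $f$ of level $N$, with $w$ acting by the Atkin--Lehner sign; in the inert case this is Chen's isogeny \cite{dSE}. We have $f(i/M)+(M^2/N)(f|w)(iM/N)=0$. Hence the operator
\[
u=\sum_{\ell\nmid m}\Bigl(e^{-2\pi m/M}+\frac{M^2}Ne^{-2\pi mM/N}w\Bigr)T_m
\]
has operator norm $O(M^2/N)$ on the $\cT$-invariant part of $J$. Indeed, the omitted terms with $\ell\mid m$ vanish in the inert case, and are $O(M^2/N)$ in the split case since $|a_\ell|=1$. The terms with $m>\ell^4$ are negligible.

By Lemma \ref{self}(1), $\sum_\tau\ip{\tau ux}y\ll hM^2/N$. The divisor $\sum_\tau\tau ux$ is effective of degree $O(kM^2)$, and it contains $y$ with multiplicity $O(\sqrt{M/m_0})$. Write each other pairing as $c_0\kappa^2-\delta(z,y)$. Then the weighted sum of the $\delta(z,y)$ is at most the right side of the lemma. For $m\le M$, the curve $C_m$ occurs in $u$ with weight $\gg\sqrt{M/m}$.
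\end{proof}

\subsection{A lower bound for the height}

\begin{lemma}\label{lower}
We have $h\gg N$. Hence $|P|^2\asymp h$ and $\kappa^2\gg1/k$.
\end{lemma}

\begin{proof}
Let $\fp$ be a degree one prime of $K$ of norm $p$, with $c^{-1}<p<cN$ for a small constant $c$. The reduction of $E'$ is ordinary, with Frobenius $(a'+f\sqrt{d_F})/2$ and $0<|a'|,|f|<\ell/2$. So $\tau(\mathrm{Frob}_\fp)$ has order greater than $2$.

If $E$ were potentially multiplicative at $\fp$, the ratio character would take the value $p^{\pm1}$. In the inert case this forces order at most $2$. In the split case it forces $a'\equiv\pm(p+1)\pmod\ell$, which is impossible by size. So $E$ has potentially good reduction. As the ratio character is unramified at $\fp$, a quadratic twist has good reduction. Its trace $a$ satisfies $a^2\equiv a'^2\pmod\ell$, so $a=\pm a'$, and we may choose the twist with $a=a'$.

The two reductions are now isogenous over $\F_p$, and their endomorphism rings have conductors dividing $f$. So there is a cyclic isogeny between them of degree $m\ll|f|\ll\sqrt p$. For small $c$ we have $m\le\sqrt N$ and $\gcd(m,p\ell)=1$. The isogeny commutes with Frobenius, whose image in $\cT$ has order greater than $2$. It therefore respects the level structures up to $\cT$.

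Thus, modulo each prime above $\fp$, the point $P$ is congruent to a point of some $\tau C_mH$. Both points are unramified at $\fp$. By \eqref{mumford} and the prime ideal theorem,
\[
\sum_{m\le\sqrt N}\delta(m)\gg\sum_\fp\log p\gg N
\]
for the pair $(H,P)$. Lemma \ref{null} with $M=\sqrt N$ bounds the left side by $O(h)$.
\end{proof}

\subsection{The trace of $P$}
Let $D$ be the sum of the conjugates of $P$ over $F[\ell]$. By \eqref{galois}, there are $O(1)$ of them, and $\sigma D=\tau(\sigma)D$ for $\sigma\in G_K$. Let $\chi_F$ be the quadratic character of $F$, and put $Q=|d_F|N/4\pi^2$ and
\[
W(y)=\frac1{2\pi i}\int_{(1)}L^{(\ell)}(1+2s,\chi_F)\,\Gamma(1+s)^2y^{-s}\frac{ds}{s^2},
\]
where the Euler factor at $\ell$ is omitted. Then $W(y)=L^{(\ell)}(1,\chi_F)\log(1/y)+O(1)$ for $y\le1$, and $W$ decays rapidly for $y\ge1$. For an ideal $\fa\subset\cO_F$ prime to $\ell$, let $|\fa|$ be its norm and $\sigma_\fa\in\Gal(F[\ell]/F)$ its Artin symbol. Define an operator on $J(F[\ell])\otimes\R$ by
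\[
\Lambda=\sum_\fa\frac{W(|\fa|/Q)}{|\fa|}\,T_{|\fa|}\sigma_\fa .
\]

\begin{prop}\label{lambda}
We have $\ip{\Lambda D}D\gg h\log\ell$.
\end{prop}

\begin{proof}
Terms with $|\fa|>\ell^3$ are negligible. Fix an ideal $\mathfrak c$ in each class, with $\mathfrak c=\cO_F$ in the principal class. If $\fa=\alpha\mathfrak c$, then $\sigma_\fa D=\tau_\fa\sigma_{\mathfrak c}D$, where $\tau_\fa$ is the class of $\alpha^{\pm1}$ in $\cT$. Two elements with the same norm and the same class in $\cT$ are congruent modulo $\ell$ up to sign. So at most $O(1+n/\ell^2)$ ideals have a given norm $n$ and a given $\tau_\fa$.

The pairing $\ip{\Lambda D}D$ is a sum of $O(1)$ expressions
\[
\sum_{\fa\sim\mathfrak c}\frac{W(|\fa|/Q)}{|\fa|}\ip{\tau_\fa T_{|\fa|}x}y,
\]
with $x,y$ conjugates of $P$ over $F$. Expand each pairing into terms $|y|^2$ and terms $c_0\kappa^2-\delta(z,y)$. The terms $c_0\kappa^2$ total $\lesssim Q\kappa^2=o(h)$. The term with $\fa=\cO_F$ and $x=y$ contributes $\gg h\log\ell$. The other terms $|y|^2$ have $|\fa|\in m_0\Z^2$, so they total at least $-O(h)$, because $W$ is bounded below.

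It remains to show that the terms $\delta$ total $o(h\log\ell)$. Those with $|\fa|=n$ contribute
\[
\ll\frac{|W(n/Q)|}n\Bigl(1+\frac nN\Bigr)\sum_{a^2\mid n}\delta(n/a^2).
\]
By Lemma \ref{null}, a dyadic range $n\asymp M\ge\sqrt N$ gives $O(1+M/N)(hM/N+h/\sqrt M)$ times the size of $W$ on that range. These ranges total $O(h)$. With $M=\sqrt N$, the same lemma gives
\begin{equation}\label{short}
\sum_{m\le\sqrt N}\delta(m)/\sqrt m\ll h(N^{-1/4}+m_0^{-1/2}).
\end{equation}
So for any $n_0$, the range $n_0<n\le\sqrt N$ contributes $O(h\log\ell/\sqrt{n_0})$.

Finally, we claim that $\delta(m,\tau)=o(h)$ for fixed $m$, uniformly in $\tau$. If $m_0\to\infty$, this follows from \eqref{short}. If $m_0$ is bounded, then $x\in\tau_0C_{m_0}y$ for some $\tau_0$. So $\delta(m,\tau)$ is at most a bounded sum of quantities $\delta(m',\tau')$ for the pair $(y,y)$, with $m'\le mm_0$. These are $o(h)$ by Lemma \ref{self}(2). Letting $n_0$ grow slowly completes the proof.
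\end{proof}

\section{An Inequality of Vojta Type}

In this section $H$ may be replaced by any of its conjugates over $F$. Define $\Phi=\Phi_{H,P}\in\EE$ by
\[
(u,\Phi)=\ip{uH}P\qquad(u\in\EE).
\]
By \eqref{galois}, $\Phi$ commutes with $\cT$. By \eqref{mumford},
\begin{equation}\label{oneside}
(Z,\Phi)\le c_0\kappa^2\deg Z\qquad(\deg Z\le\ell^{10}).
\end{equation}
Our aim is the following bound.

\begin{prop}\label{vojta}
We have $\|\Phi\|^2\le\ell^{-1/25}\kappa^2$.
\end{prop}

\subsection{Arithmetic volumes}
We use three facts about adelic line bundles on a projective surface over a number field; see \cite{Yu} and \cite[\S5.2]{YZ}. If $M$ and $A$ are nef, then $\vol(M)=M^3$ and $\vol(M-A)\ge M^3-3M^2A$. If $L$ is big, then its pullback to some birational model is a sum of a nef class $M$ and an effective class, with $M^3$ arbitrarily close to $\vol(L)$. Below, $Y+c$ denotes $Y$ with all heights raised by the constant $c$.

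\begin{lemma}\label{volume}
Let $Y$ be an adelic class on a product of two curves whose underlying bundle is ample. Suppose that $Y+A$ is nef, where $A$ is the pullback of a nef class $A_0$ of positive degree on the first curve. Then $\vol(Y+c)\ge(Y+c)^3$ for all large $c$.
\end{lemma}

\begin{proof}
For $0\le s\le1$, put $L_s=(Y+A)-sA+c$. Take $c\ge A_0^2/\deg A_0$ so large that $L_s^3>0$ for all $s$. If $B$ is effective on a birational model, the projection formula gives
\[
B\cdot L_s\cdot A=B\cdot(Y+A)\cdot A+\deg(B|_{\text{fibre}})(c\deg A_0-sA_0^2)\ge0 .
\]
So if $L_s=M+B$ with $M$ nef and $B$ effective, then $M^2A\le ML_sA\le L_s^2A$. Whenever $L_s$ is big, the facts above therefore give
\[
\vol(L_{s+e})\ge\vol(L_s)-3eL_s^2A\qquad(e>0).
\]
We have $\vol(L_0)=L_0^3$ and $\frac d{ds}L_s^3=-3L_s^2A$. Passing from $s=0$ to $s=1$ in steps of size tending to zero proves the lemma.
\end{proof}

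\subsection{The basic inequality}
Put $\eta=\ell^{1/200}$. For $\ell^{-1/8}\le\eps\le1$, put
\[
\beta=\frac{\eta^3}{k\eps^2},\qquad\theta=\frac{\eps^2\kappa^2}\beta .
\]
By Lemma \ref{lower}, each of $\beta$, $\kappa^2$ and $\eps\kappa$ is $o(\theta)$. For $t\in\EE$, let $\vartheta(t)$ be the maximum of $|(t,Z)|/\deg Z$ over the finitely many Hecke curves of degree at most $g$.

\begin{lemma}\label{basic}
If $t\in\EE$ commutes with $\cT$, then $(t,\Phi)\le\eps\kappa\|t\|+\beta\vartheta(t)$.
\end{lemma}

\begin{proof}
Call the right side $A$, and suppose that $(t,\Phi)>A$. Put
\[
d_1=\frac A\beta,\qquad d_2=\min\Bigl(d_1,\frac A{\eta\kappa^2}\Bigr),\qquad a=\frac A\eta,\qquad b=\frac A{\eta h}.
\]
Using $A\ge\eps\kappa\|t\|$ and $h\gg N$, we find
\begin{equation}\label{params}
d_1\ge\vartheta(t),\qquad\|t\|^2=o(d_1d_2),\qquad a=o(d_1),\qquad kb=o(d_2).
\end{equation}
After a small perturbation, we may assume that $t$ and these numbers are rational. Let $\cP_t$ be the pullback to $X\times X$ of the Poincar\'e bundle that has height $-\ip{tx}y$. Let $\xi_1,\xi_2$ be the two pullbacks of $\xi$, and put
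\[
Y_t=d_1\xi_1+d_2\xi_2+\cP_t .
\]

\emph{Step One: ampleness.} For a $\Q$-irreducible curve $C$ with projections of degrees $p,q$, we have $Y_t\cdot C=2(d_1p+d_2q)-(t,C)$. This is positive for fibres, and for Hecke curves of degree at most $g$ because $d_1\ge\vartheta(t)$. For all other curves, Lemma \ref{small} and \eqref{castel} give $\|C\|\ll\sqrt{pq}$, so it is positive by \eqref{params}. The self-intersection is positive on every component. By Nakai's criterion, the bundle underlying $Y_t$ is ample. The same holds for $Y_{-t}$ and for $Y_t-kb\,\xi_2$.

From now on we restrict to the geometric component containing $(H,P)$. It contains $k/2$ points $(\tau H,\tau P)$ with distinct second coordinates. At each of them $\cP_t$ has height less than $-A$.

\emph{Step Two: discs.} For $x\in\{H,P\}$ and each place $v$, choose an embedded disc centred at $x$, with coordinate $z_v$. For $v\nmid\ell\infty$ take the residue disc. For $v\mid\ell$ take a slightly shrunk component of the complement of the reduction graph. For $v\mid\infty$ take a hyperbolic disc of radius $\asymp1/(1+\log^+|j(x)|_v)$. Let $\omega_x$ be the cotangent line at $x$, normed by $\|dz_v\|=1$.

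On the disc, $\fg_v(x,\cdot)=-\log|z_v|+r_v$ with $r_v$ subharmonic. Restricting \eqref{global} to the diagonal gives
\[
\deg\omega_x=|x|^2-2h_\xi(x)+\sum_vr_v(0).
\]
Now $r_v(0)$ is at most the mean of $\fg_v(x,\cdot)$ on the boundary. This is $0$ for $v\nmid\ell\infty$. It is $O(\log\ell)$ for $v\mid\ell$, by the description of the graph. It is $O(\log\ell+\log^+|j(x)|_v)$ for $v\mid\infty$, by \eqref{push} and Lemma \ref{green}(1). Therefore $\deg\omega_H\lesssim1$ and $\deg\omega_P\ll h$, in the sense of upper bounds. We transport the discs by $\cT$.

\emph{Step Three: jets.} Give $z_1^{i_1}z_2^{i_2}$ the weight $i_1/a+i_2/b$, perturbed slightly so that there are no ties. Let $s$ be a section of $nY_t$ with supremum norm at most $1$ at $v$. Consider the coefficient of the monomial of least weight in its expansion at $(\tau H,\tau P)$.

If $v$ is finite, the metric is constant on the bidisc, so this coefficient has norm at most $1$. If $v$ is infinite, the monomial is a vertex of the Newton polygon. So the logarithm of the coefficient is at most the mean of $\log|s|$ over the boundary torus. The weight function of $\cP_t$ is harmonic in each variable, so its mean equals its central value. For $\xi$ the two differ by $O(1/I)$. Thus the norm of the coefficient is at most $\exp O(nd_1/I)$.

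Suppose that the weight is less than $n$. The degree of the line containing the coefficient, plus the height of the coefficient map, is then at most
\[
n\bigl(d_1h_\xi(H)+d_2h_\xi(P)-A+O(d_1/I)\bigr)+i_1\deg\omega_H+i_2\deg\omega_P\le-nA/2 .
\]

For large divisible $n$, the sections of $nY_t$ take arbitrary jets of weight less than $n$ at all $k/2$ points simultaneously. Indeed, since $Y_t-kb\,\xi_2$ is ample, they surject onto the sections over the $2nb$-fold thickenings of the fibres $X\times\{\tau P\}$. On these fibres the degree $nd_1$ exceeds $2na+2g$. Ordering the jets by weight, we obtain $\gg kabn^2$ steps of a flag in $H^0(nY_t)$, each of degree at most $-nA/2$.

\emph{Step Four: small points.} Consider the pairs $(x,y)$ for which $j(x)$ and $j(y)$ are roots of unity and $\ip{tx}y\ge0$. They are Zariski dense, because $\ip{tx}y$ sums to zero as $y$ runs over a fibre of $j$. At these pairs $Y_t$ has height at most $0$. Evaluating at them, we complete the flag by steps of degree at most $0$.

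By the slope inequality \cite{Bo} and \cite{GS}, $\widehat h^0(n(Y_t+c))$ is at most $o(n^3)$ plus the sum of the positive parts of these degree bounds, each raised by $nc$. Hence for $c\ge A$,
\begin{equation}\label{upper}
\vol(Y_t+c)\le3c\deg(Y_t)-c_1kabA,
\end{equation}
where $\deg(Y_t)$ is the geometric self-intersection and $c_1>0$ is absolute.

For $e>0$, add to $Y_t$ the class with height $e|y|^2/2$. The result satisfies the hypothesis of Lemma \ref{volume}, since $|tx|^2/2e-\ip{tx}y+e|y|^2/2$ is the height of a nef class. The degree bounds above change by $O_{\ell,t,P}(en)$, independently of $c$. As $(Y+c)^3=Y^3+3c\deg Y$, comparing Lemma \ref{volume} with \eqref{upper} and letting $e\to0$ gives
\[
Y_t^3\le-c_1kabA .
\]
The same argument for $-t$, using only the small points, gives $Y_{-t}^3\le0$.

\emph{Step Five.} In $Y_t^3+Y_{-t}^3$ the terms of odd degree in $t$ cancel, and the terms involving $\xi_i^2$ vanish. By the Faltings--Hriljac formula, $-\xi_1\cP_t^2\le\xi\cdot L_{t^*t}$ and $-\xi_2\cP_t^2\le\xi\cdot L_{tt^*}$. So Lemma \ref{green}(3) gives
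\[
\frac{kA^3}{\eta^2h}=kabA\ll-(Y_t^3+Y_{-t}^3)\lesssim\frac{d_1\|t\|^2}g\le\frac{A^3}{\beta\eps^2h}=\frac{kA^3}{\eta^3h}.
\]
This is impossible for large $\ell$.
\end{proof}

\subsection{Removing the Hecke curves}
We would like to take $t=\Phi$ in Lemma \ref{basic}, but \eqref{oneside} bounds $(Z,\Phi)$ on one side only.

\begin{lemma}\label{decomp}
For each $\eps$ we can write $\Phi=t-R$, where $R=\sum_{\deg Z\le g}a_ZZ$ with $a_Z\ge0$, in such a way that
\[
\|t\|\ll\eps\kappa,\qquad(t,\Phi)\ll\eps^2\kappa^2,\qquad B:=\sum a_Z\deg Z\ll\beta,
\]
and $(t,Z)\ge-\theta\deg Z$ for every Hecke curve $Z$.
\end{lemma}

\begin{proof}
Let $t$ be the point nearest to $\Phi$ in the polyhedron defined by $(t,Z)\ge-\theta\deg Z$ for $\deg Z\le g$. By uniqueness, $t$ commutes with $\cT$. By Lagrange multipliers, $t=\Phi+R$ with $a_Z\ge0$, and $(t,Z)=-\theta\deg Z$ whenever $a_Z>0$. If $a_Z=0$, then \eqref{castel} and \eqref{oneside} give $(t,Z)\le(c_0\kappa^2+4B)\deg Z$. So Lemma \ref{basic} yields
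\[
\|t\|^2+\theta B=(t,\Phi)\le\eps\kappa\|t\|+\beta(\theta+c_0\kappa^2+4B).
\]
Since $\beta,\kappa^2=o(\theta)$ and $\beta\theta=\eps^2\kappa^2$, the three bounds follow. If $\deg Z>g$, then $|(t,Z)|\ll\eps\kappa\deg Z=o(\theta\deg Z)$ by \eqref{castel}.
\end{proof}

The next lemma uses the endomorphisms of $E'$. They make $H$ one of its own Hecke translates in many ways.

\begin{lemma}\label{weak}
Let $\cS$ be a set of Hecke curves of degree at most $g$, with total degree $\mu$. For each $\eps$,
\[
-\sum_{Z\in\cS}(Z,\Phi)\lesssim\theta\mu+\eps\kappa\sqrt{g\mu}.
\]
\end{lemma}

\begin{proof}
Let $p\ne\ell$ be a prime that is the norm of an element of $\cO_F$. Then $H\in\tau_pC_pH$ for some $\tau_p\in\cT$. If $Z=Z_\ell C_m$ and $p\nmid m$, then $Z_p=Z\circ\tau_pC_p$ is a Hecke curve of degree $(p+1)\deg Z$, and $Z_pH$ contains $ZH$. By \eqref{mumford},
\[
(Z_p,\Phi)\le(Z,\Phi)+c_0\kappa^2p\deg Z .
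\]
On the other hand, Lemma \ref{decomp} and \eqref{castel} give $(Z_p,\Phi)\ge-(\theta+4B+2ga_{Z_p})\deg Z_p$. Hence
\[
-(Z,\Phi)\ll\theta p\deg Z+ga_{Z_p}\deg Z_p .
\]
Let $M=\log^3\ell+\sqrt{g\beta/\theta\mu}$. For each $Z$, there are $\gg M/\log M$ permitted primes in $(M,2M]$. Average over them and sum over $\cS$. A given Hecke curve equals $Z_p$ for $O(\log\ell)$ pairs $(Z,p)$. So the total is $\lesssim\theta M\mu+g\beta/M$, which is the stated bound.
\end{proof}

\begin{proof}[Proof of Proposition \ref{vojta}]
Apply Lemma \ref{decomp} with $\eps_2=\ell^{-1/32}$ and Lemma \ref{weak} with $\eps_1=\eps_2^4$. We index $\beta$ and $\theta$ accordingly. Put $\nu^2=g\sum a_Z^2\deg Z$, and let $\mu(a)$ be the total degree of the curves with $a_Z>a$. Then $\int\mu(a)\,da=B$ and $ga^2\mu(a)\le\nu^2$. Also $\mu(a)\le\ell^{O(1)}$, and $\mu(a)=0$ for $a>\nu$. So $\int\sqrt{g\mu(a)}\,da\lesssim\nu$. Applying Lemma \ref{weak} to the sets $\{a_Z>a\}$ and integrating, we get
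\[
\|\Phi\|^2=(t,\Phi)-(R,\Phi)\lesssim\eps_2^2\kappa^2+\theta_1\beta_2+\eps_1\kappa\nu .
\]
Here $\theta_1\beta_2=\eps_1^4\eps_2^{-2}\kappa^2$. By Lemmas \ref{orth} and \ref{lower},
\[
\nu\lesssim\|R\|+\sqrt\ell\,\beta_2\ll\|\Phi\|+\eta^3\eps_2^{-2}\kappa .
\]
Hence $\|\Phi\|^2\lesssim\eta^3\eps_2^2\kappa^2$. Since $\frac1{16}-\frac3{200}>\frac1{25}$, the proposition follows.
\end{proof}

\section{Heegner Points}\label{heegner}

\subsection{The Gross--Zagier formula}
Decompose $J(F[\ell])\otimes\mathbb C$ under the Hecke operators, $\cT$ and $\Gal(F[\ell]/F)$, and extend $\ip\cdot\cdot$ to a hermitian form. Consider pairs $\chi=(\pi,\Psi)$, where $\pi$ is a weight two cuspidal representation of $\PGL_2(\mathbb A)$ occurring in $X$, and $\Psi$ is a character of $\Gal(F[\ell]/F)$. We require that the character $\psi$ of $\cT$ induced by $\Psi$ occur in the vectors of $\pi$ of the level of $X$. It then occurs once. By \eqref{galois}, $H=\sum H_\chi$ and $D=\sum D_\chi$, with components in the $(\pi,\psi,\Psi)$-eigenspaces.

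Let $L(s,\chi)$ be the Rankin--Selberg $L$-function, with centre $\frac12$. We use two theorems.
\begin{itemize}
\item (Yuan--Zhang--Zhang \cite[Theorem 1.2]{YZZ}.) The function $L(s,\chi)$ has sign $-1$, and
\[
|H_\chi|^2=c_F\frac{L'(\frac12,\chi)}{I\,L(1,\pi,\mathrm{ad})}\prod_p\alpha_p .
\]
Here $c_F\asymp1$, and $\alpha_p$ is the normalized toric integral of the matrix coefficient of a unit vector in the $\psi$-eigenline.
\item (Nekov\'a\v r \cite[Theorem 3.2]{Ne}, extending Kolyvagin.) If $\pi$ has no CM and $H_\chi\ne0$, then the $(\pi,\psi,\Psi)$-eigenspace has dimension one.
\end{itemize}

We have $\alpha_p=1$ for $p\nmid\ell d_F$. For $p\mid d_F$, the integral is a fixed positive multiple of $1\pm a_p(\pi)/(p+1)$, up to local factors of size $\asymp1$. If $\ell$ is inert, the torus is compact and the vector is an eigenvector, so $\alpha_\ell\asymp1$. If $\ell$ splits, the Kirillov function of the vector is $|y|^{1/2}$ or $|y|$ times a unitary character on $\Z_\ell$. The integral is then a geometric series, and again $\alpha_\ell\asymp1$. Since $L(1,\pi,\mathrm{ad})\lesssim1$, we conclude that
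\begin{equation}\label{gz}
|H_\chi|^2\gtrsim L'(\tfrac12,\chi)/g\ge0 .
\end{equation}

The conductor of $L(s,\chi)$ is $(d_FN)^2$. In the inert case, the base change of $\pi_\ell$ is attached to two tame characters, and $\psi$ differs from both because it occurs in $\pi_\ell^U$. So the exponent at $\ell$ is $4$ and the Euler factor is $1$. In the split case, each of the two twists of $\pi_\ell$ by a local component of $\Psi$ has exponent $1$. The approximate functional equation now shows that $\Lambda$ acts on the $\chi$-eigenspace by
\begin{equation}\label{afe}
\tfrac12L'(\tfrac12,\chi)+O(\ell^{-1/3}).
\end{equation}
The error comes from the terms divisible by $\ell$ in the split case. The same formula gives $L'(\frac12,\chi)\lesssim\ell$.

\subsection{Proof of Proposition \ref{cm}}
By Proposition \ref{lambda}, \eqref{afe} and $|D|^2\ll h$,
\[
\sum_\chi L'(\tfrac12,\chi)|D_\chi|^2\gg h\log\ell .
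\]
A CM representation $\pi$ in this sum has CM by $\Q(\sqrt{-\ell})$, with $\ell\equiv3\pmod4$. It is supercuspidal at $\ell$, so it occurs only in the inert case. There are $\lesssim\sqrt\ell$ such $\pi$, by the class number bound. By Lemma \ref{self}(3), they contribute $\lesssim\sqrt\ell\cdot\ell\cdot\ell h/g=o(h)$, with a power of $\ell$ to spare.

For the other $\pi$, Nekov\'a\v r's theorem gives $|\ip{H_\chi}{D_\chi}|=|H_\chi||D_\chi|$. Together with \eqref{gz}, this shows that
\begin{equation}\label{big}
\sum_\chi|\ip{H_\chi}{D_\chi}|^2\gtrsim h/g=\kappa^2 .
\end{equation}

On the other hand, the projectors $e_{\pi,\psi}\in\EE\otimes\mathbb C$ are orthogonal and have norm $\sqrt2$. By orthogonality of the characters $\Psi$, the left side of \eqref{big} is the average over $\sigma\in\Gal(F[\ell]/F)$ of
\[
\sum_{\pi,\psi}|\ip{e_{\pi,\psi}\sigma H}D|^2\le2\|\Phi_{\sigma H,D}\|^2 .
\]
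Heights are Galois invariant, so $\Phi_{\sigma H,D}$ is a sum of $O(1)$ elements $\Phi_{H',P}$ with $H'$ conjugate to $H$ over $F$. By Proposition \ref{vojta}, the left side of \eqref{big} is $O(\ell^{-1/25}\kappa^2)$. This is a contradiction for large $\ell$. It proves Proposition \ref{cm}, and with it Theorems \ref{criterion}--\ref{family}. \qed

\section{Remarks on higher torsion}

Theorem \ref{uniform} also controls the whole adelic image for larger torsion subgroups.

\begin{cor}
The index of $\rho_E(G_K)$ in $\GL_2(\widehat\Z)$ is bounded in terms of $K$, as $E/K$ ranges over the non-CM curves that are semistable or have $\#E(K)_{\mathrm{tors}}\ge4$.
\end{cor}

\begin{proof}
Zywina \cite[\S1.2]{Zy2} bounds the index in terms of $K$, outside finitely many $j$-invariants, for the curves with $\rho_{E,\ell}(G_K)\supseteq\SL_2(\F_\ell)$ for all $\ell>19$. For $\ell>19$, the modular curves of subgroups not containing $\SL_2(\F_\ell)$ have genus at least $2$. So by Theorem \ref{uniform} and Faltings' theorem, Zywina's hypothesis excludes only finitely many more $j$-invariants. For each excluded one, Serre's theorem applies, and a quadratic twist changes the index by a factor of at most $2$.
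\end{proof}

Torsion subgroups of order at most $3$ are not covered. They allow inertia of order $3$, $4$ or $6$ at arbitrarily many primes. The field over which $E$ becomes congruent to a CM curve is then no longer confined to a finite list, and our argument does not apply.

\end{document}
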